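\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\CC}{{\overline \C}}
\newcommand{\CR}{{\overline \R}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{othertheorem}{Theorem}
\renewcommand{\theothertheorem}{\Alph{othertheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Completely invariant Julia sets of two rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational function of degree at least two. We determine when the Riemann sphere is the only infinite closed set completely invariant under $f$ and $g$, for every rational $g$ of degree at least two with a different Julia set. This happens exactly when every attracting cycle of $f$ is superattracting, $f$ has no parabolic cycle, and the Julia set of $f$ is not a circle or a circular arc. The necessity of this condition disproves a conjecture of Stankewitz, Sugawa and Sumi. For its sufficiency we prove that two rational functions with the same Julia set, other than the sphere, a circle or an arc, have the same measure of maximal entropy.
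\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the closed sets that are completely invariant under two rational functions at once. For a semigroup $G$ of rational functions, the smallest closed set with at least three points that is completely invariant under all of $G$ is denoted $E(G)$. Stankewitz \cite{S1} proved that $E(G)$ is the Riemann sphere $\CC$ as soon as $G$ contains two polynomials with different Julia sets.

For rational functions, $E(G)$ can also be a circle \cite{S2} or a circular arc \cite{SSS}. Stankewitz, Sugawa and Sumi, amending conjectures of Hinkkanen and Martin, conjectured that there is no further possibility when $G$ contains two maps with different Julia sets \cite[Conjecture 1.3]{SSS}.

We shall show that the answer is governed by the cycles that are parabolic, or attracting with nonzero multiplier. If one element of $G$ has no such cycle, then the conjectured conclusion holds. If two maps both have such a cycle, then it fails after one of them is conjugated by a suitable M\"obius map. This yields the exact list of the maps $f$ for which the conclusion of Stankewitz's theorem holds with every rational partner $g$. We also show that what matters about two polynomials is only that they share a fixed point which is superattracting for one of them.

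The main difficulty is the case in which $E(G)$ is the Julia set of one element. It contains the old problem of when two rational functions have the same Julia set. Suppose that this set is not the sphere, a circle or an arc. Building on Levin's theorem on symmetries \cite{Le}, Levin and Przytycki \cite{LP} proved that the two functions then have the same measure of maximal entropy, provided that there are no parabolic basins, Siegel discs or Herman rings. They also characterized equality of the measures by a functional equation. Local versions are studied in \cite{DFG,JX}, and the general problem is recorded as open in the introduction of \cite{Du}. We remove the restriction on the Fatou components, and we assume only that the Julia set of one function is completely invariant under the other.

\section{Definitions and basic facts}

A \emph{rational semigroup} is a semigroup, under composition, of rational functions of degree at least two \cite{HM}. We write $\langle f,g\rangle$ for the semigroup generated by $f$ and $g$, $f^n$ for the $n$th iterate of $f$, and $J_f$ and $N_f$ for its Julia and Fatou sets. The disc with center $z$ and radius $r$ is $D(z,r)$, and $\D=D(0,1)$. Standard facts on iteration, including Sullivan's theorem and the finiteness and classification of periodic Fatou components, are used as in \cite{Mi}.

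\begin{definition}
A set $S$ is \emph{completely invariant} under $h$ if $h^{-1}(S)=S$. For a rational semigroup $G$, the \emph{completely invariant Julia set} $E(G)$ is the intersection of all closed sets with at least three points that are completely invariant under every element of $G$.
\end{definition}

The set $E(G)$ is closed and completely invariant, and it contains $J_f$ for each $f\in G$. Each element of $G$ maps every component of $\CC\setminus E(G)$ properly onto a component.

\begin{definition}
A subset of $\CC$ is \emph{smooth} if it is $\CC$, a circle, or a closed arc of a circle. A cycle is \emph{weakly attracting} if its multiplier $\lambda$ satisfies $0<|\lambda|<1$ or is a root of unity.
\end{definition}

For a nonconstant rational function $h$ and a probability measure $\nu$ without atoms, put $h^\sharp\nu=h^*\nu/\deg h$. This is again a probability measure without atoms, and $(h\circ k)^\sharp=k^\sharp h^\sharp$. If $\deg f\ge2$, the measure of maximal entropy $\mu_f$ is the only such measure fixed by $f^\sharp$, and its support is $J_f$ (see \cite{FLM,Ly}). In particular $\mu_{f^n}=\mu_f$.

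Two examples show what can happen when $E(G)\ne\CC$.

\begin{example}[compare \cite{S2,SSS}]\label{exsmooth}
The circle $\CR=\R\cup\{\infty\}$ is completely invariant under $2z-1/z$. Substituting $z=u^2$, one sees that the arc $[0,\infty]$ is completely invariant under $(2z-1)^2/z$. Both maps have an attracting fixed point at $\infty$. Thus if $J_f$ is a circle or an arc, then a M\"obius conjugate $g$ of one of them satisfies $J_g\neq J_f=E(\langle f,g\rangle)$.
\end{example}

\begin{example}\label{exklein}
Let
\[
f(z)=\frac{z+z^2}{2},\qquad M(z)=\frac3{10}+\frac{10^{-3}}{z-3/10},\qquad g=M\circ f\circ M^{-1}.
\]
We shall see that $E(\langle f,g\rangle)$ omits the annulus $1/40<|z-3/10|<1/25$, which separates $J_f$ from $J_g$. So the conjecture of \cite{SSS} is false, even when one generator is a quadratic polynomial.
\end{example}

Our main result says that the phenomena in these examples are the only obstructions. In Theorems \ref{main}--\ref{klein}, $f$ and $g$ are rational functions of degree at least two.

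\begin{theorem}\label{main}
The following conditions on $f$ are equivalent.
\begin{enumerate}
\item[(a)] $E(\langle f,g\rangle)=\CC$ for every $g$ with $J_g\ne J_f$.
\item[(b)] $f$ has no weakly attracting cycle, and $J_f$ is neither a circle nor an arc of a circle.
\end{enumerate}
\end{theorem}

The next theorem treats arbitrary semigroups. Taking $p=\infty$ in part (b) recovers the theorem of \cite{S1}.

\begin{theorem}\label{semigroup}
Let $G$ be a rational semigroup containing $f$ and $g$ with $J_f\ne J_g$.
\begin{enumerate}
\item[(a)] If some element of $G$ has no weakly attracting cycle, then $E(G)$ is smooth.
\item[(b)] If $f$ and $g$ have a common periodic point $p$, then $E(G)$ is smooth. If moreover $p$ is superattracting for $f$, then $E(G)=\CC$.
\end{enumerate}
\end{theorem}

Part (a) cannot be improved by any condition on the conjugacy classes of $f$ and $g$.

\begin{theorem}\label{klein}
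If $f$ and $g$ each have a weakly attracting cycle, then $g$ has a M\"obius conjugate $\tilde g$ such that $J_f\cap J_{\tilde g}=\emptyset$ and $E(\langle f,\tilde g\rangle)$ is disconnected.
\end{theorem}

Theorems \ref{main} and \ref{semigroup}(a) rest on the following extension of the result of \cite{LP}.

\begin{theorem}\label{same}
Let $f$ be a rational function of degree at least two such that $J_f$ is not smooth. If $g$ is a nonconstant rational function with $g^{-1}(J_f)=J_f$, then $g^\sharp\mu_f=\mu_f$. In particular, if $\deg g\ge2$, then $\mu_g=\mu_f$ and $J_g=J_f$.
\end{theorem}

\section{Auxiliary results}

In this section $G$ is a rational semigroup, $E=E(G)$ and $W=\CC\setminus E$.

\begin{definition}
A \emph{symmetry} on a domain $V$ is a nonconstant holomorphic map $\sigma:V\to\CC$ with $\sigma^{-1}(E)=E\cap V$.
\end{definition}

Elements of $G$ are symmetries, as are compositions and local inverses of symmetries. A nonconstant locally uniform limit of univalent symmetries is a symmetry, because $E$ is closed and the inverses converge too. We keep the word when the maps are read in a local coordinate.

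If $q$ is a repelling fixed point of $f\in G$ with multiplier $\lambda$, a \emph{Poincar\'e function} at $q$ is a meromorphic function $\psi$ on $\C$ with
\[
\psi(0)=q,\qquad \psi'(0)\ne0,\qquad f(\psi(z))=\psi(\lambda z).
\]
It omits at most two values, and the closed set $K=\psi^{-1}(E)$ satisfies $\lambda K=K$. At a periodic point we use an iterate of $f$.

The first lemma moves local questions about $E$ to a repelling point. It refines Lemmas 1 and 2 of \cite{S1}.

\begin{lemma}\label{transport}
Let $f\in G$ and let $V$ be an open set meeting $E$. Then some univalent symmetry maps a neighborhood of a repelling periodic point of $f$ into $V$. Consequently $E$ is perfect, and $E$ is nowhere dense unless $E=\CC$.
\end{lemma}

\begin{proof}
Consider chains $z_0,\dots,z_n$ with $z_0\in J_f$ in which, for each $i$, either $z_{i+1}=g_i(z_i)$ or $z_i=g_i(z_{i+1})$ with $g_i\in G$. Their endpoints form a completely invariant subset of $E$. Since rational maps are continuous and open, its closure is completely invariant, and so equals $E$. Hence some chain ends in $V$.

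Every point near $z_0$ starts a chain of the same pattern that ends in $V$. Only finitely many of these chains contain a critical point of one of the $g_i$. As repelling periodic points are dense in the perfect set $J_f$, we may assume that $z_0$ is one of them and that the chain contains no such critical point. Composing the maps $g_i$ and their local inverses along the chain gives the symmetry.

Since $z_0$ is not isolated in $E$, the set $V\cap E$ is infinite. If $V\subset E$, then $E$ contains a neighborhood of $z_0$, whose images under the iterates of $f$ have dense union in $\CC$.
\end{proof}

We say that $E$ is \emph{foliated} near one of its points if some conformal coordinate takes a neighborhood of that point onto a rectangle in which $E$ is a union of full horizontal segments. We shall use the following result of Bergweiler and Eremenko \cite{BE}.

\begin{othertheorem}\label{BE}
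If $\psi$ is meromorphic in $\C$ and the preimages of four distinct points of $\CC$ are contained in $\R$, then $\psi(\R)$ lies in a circle.
\end{othertheorem}

\begin{lemma}\label{foliated}
If $E$ is foliated near some point, then $E$ is smooth.
\end{lemma}

\begin{proof}
Assume $E\ne\CC$. By Lemma \ref{transport}, $E$ is foliated near a repelling fixed point of an element of $G$. Let $\lambda,\psi,K$ be as above. After a linear change of the variable of $\psi$, the foliating coordinate for $K$ near $0$ is a map $h(z)=z+O(z^2)$. For $z\in K$, $t\in\R$ and large $n$, the point
\[
\lambda^n h^{-1}\bigl(h(\lambda^{-n}z)+|\lambda|^{-n}t\bigr)=z+(\lambda/|\lambda|)^nt+O(|\lambda|^{-n})
\]
lies in $K$. Letting $(\lambda/|\lambda|)^n\to1$ along a subsequence gives $z+t\in K$. So $K=\R+iT$, where $T\subset\R$ is closed and nowhere dense and contains $0$. Since $\lambda K=K\neq\C$, the number $\lambda$ is real and $\lambda T=T$.

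We claim that $T=\{0\}$. Suppose not, so that $T$ accumulates at $0$. Let $g_1,g_2\in G\cup\{\id\}$. We show that, for all but countably many $x\in\R$,
\begin{equation}\label{real}
g_2(\psi(z))=g_1(\psi(x))\quad\Longrightarrow\quad z\in\R .
\end{equation}
Discard those $x$ for which $g_1(\psi(x))$ is a critical value of $g_2\circ\psi$. A solution $z$ then determines a holomorphic germ $\sigma$ with $\sigma(x)=z$ and $g_2\circ\psi\circ\sigma=g_1\circ\psi$. For small $y\in T$, it maps a fixed-length horizontal segment through $x+iy$ into $K$, hence into a horizontal line. So $\Im\sigma'$ vanishes on segments that accumulate on $\R$. By real analyticity it vanishes identically, and $\sigma(\zeta)=a\zeta+b$ with $a$ real and nonzero.

The functional equation now holds in all of $\C$, so $y\mapsto ay+\Im b$ maps $T$ onto itself. If $\Im b\ne0$, its commutator with $y\mapsto\lambda y$ is a nontrivial translation preserving $T$. Conjugating by powers of $\lambda$ gives arbitrarily small translations preserving $T$, which is impossible. Hence $b$ is real, and \eqref{real} follows.

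Let $Y$ be the closure of $\psi(\R)$. Removing countably many points from $\R$ does not change $Y$. Recall also that $\psi$ omits at most two values, and that taking preimages under a continuous open map commutes with taking closures. Thus \eqref{real} for the pairs $(g,\id)$ and $(\id,g)$ shows that $Y$ is completely invariant under each $g\in G$, so that $E\subset Y$. For the pair $(\id,\id)$ it gives $\psi^{-1}(Y)\subset\R$. Hence $K\subset\R$, and the claim follows.

So $K=\R$. Since $E$ is perfect, it is the closure of $\psi(\R)$, and hence is connected. By Theorem \ref{BE} it lies in a circle.
\end{proof}

The circles in the next proof appear in \cite[Lemma 5]{S1} for the basin of infinity of a polynomial, and in \cite{MS} as closures of grand orbits.

\begin{lemma}\label{super}
Suppose $E\ne\CC$ and let $f\in G$. Then every point of $E\setminus J_f$ lies in the basin of a weakly attracting cycle of $f$. In particular, $E$ contains no superattracting periodic point of $f$.
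\end{lemma}

\begin{proof}
Otherwise, after replacing $f$ by an iterate, $E$ meets an invariant Siegel disc or Herman ring, or contains a superattracting fixed point. In a rotation domain, the closed invariant set $E$ is a union of concentric circles in the linearizing coordinate. Near a superattracting point we have $f(z)=z^k$ in the B\"ottcher coordinate. There $E$ is invariant under multiplication by all $k^n$th roots of unity, so it is again a union of concentric circles.

Since $E$ is perfect, one of these circles is nondegenerate, and $E$ is foliated near its points. By Lemma \ref{foliated}, $E$ is a circle or an arc. But such a set cannot contain both a Jordan curve in $N_f$ and the nonempty set $J_f$.
\end{proof}

When $E$ is a Julia set, the following lemma is Levin's theorem \cite{Le} (see also \cite[Theorem 2.1]{DFG}). The rescaling at a repelling point is his idea.

\begin{lemma}\label{discrete}
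Suppose that $E$ is not smooth. If $\sigma_n$ are symmetries on a domain meeting $E$ which converge locally uniformly to a nonconstant map, then the sequence $\sigma_n$ is eventually constant.
\end{lemma}

\begin{proof}
Fix $f\in G$. We first show that if symmetries $\tau_n$ converge to the identity near a repelling periodic point $q$ of $f$, then $\tau_n(q)=q$ for large $n$. Use a Poincar\'e function at $q$ as a coordinate, and suppose that $\tau_n(0)\ne0$ for infinitely many $n$. For these $n$ choose $k_n\to\infty$ with $1\le|\lambda^{k_n}\tau_n(0)|<|\lambda|$. A subsequence of the maps $\lambda^{k_n}\tau_n(\lambda^{-k_n}z)$ converges locally uniformly in $\C$ to $z+t$, with $t\ne0$. Thus $K$ is invariant under translation by $t$, and hence by every $\lambda^{-j}t$. The closed group of translations preserving $K$ is not discrete, so it contains a line. Then $E$ is foliated near $q$, contrary to Lemma \ref{foliated}.

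Now suppose that the lemma fails. Near a point of $E$ that is not critical for the limit map, the symmetries $\sigma_{n+1}^{-1}\circ\sigma_n$ converge to the identity, and infinitely many of them differ from it. By Lemma \ref{transport} we obtain symmetries $\tau_n\ne\id$ converging to the identity near a repelling periodic point $q$ of $f$. In the Poincar\'e coordinate we may assume $\tau_n(0)=0$, by the first paragraph.

If $\tau_n'(0)\ne1$ for infinitely many $n$, consider the corresponding symmetries
\[
z\mapsto\tau_n'(0)z=\lim_{k\to\infty}\lambda^k\tau_n(\lambda^{-k}z).
\]
Otherwise fix $n$ with $\tau_n'(0)=1$, and consider $z\mapsto\lambda^k\tau_n(\lambda^{-k}z)$ for large $k$. In both cases we get symmetries that converge to the identity on a small disc about $0$ and have no fixed point in it other than $0$. This disc contains another repelling periodic point of $f$, where the first paragraph is contradicted.
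\end{proof}

Finally we record how a relation between two maps identifies their measures.

\begin{lemma}\label{relation}
Let $v,w\in G$. If $v^a\circ w\circ v^l=v^b\circ w$ for some $a,b\ge0$ and $l\ge1$, then $\mu_w=\mu_v$. In particular, commuting maps have the same measure.
\end{lemma}

\begin{proof}
Pulling back $\mu_v$ by both sides gives $(v^l)^\sharp(w^\sharp\mu_v)=w^\sharp\mu_v$. Hence $w^\sharp\mu_v=\mu_{v^l}=\mu_v$, and so $\mu_v=\mu_w$.
\end{proof}

\section{Proofs of the main results}

We first prove four lemmas, in all of which \emph{$E=E(G)$ is assumed not to be smooth}. The hyperbolic distance, of curvature $-1$, in a component $U$ of $W$ is denoted $\rho$.

\begin{lemma}\label{fixed}
If $f,g\in G$ have a common fixed point $p\in E$, then $\mu_f=\mu_g$.
\end{lemma}

\begin{proof}
We use local coordinates in which $p=0$. By Lemma \ref{super}, neither multiplier is zero. Suppose first that one of them, say $f'(0)$, has modulus different from $1$. In the Koenigs coordinate of $f$, let $\kappa$ be whichever of $f'(0)^{\pm1}$ lies in $\D$. The symmetries $\kappa^{-n}g(\kappa^nz)$ converge to $g'(0)z$ near $0$. By Lemma \ref{discrete}, $g$ is linear in this coordinate. So $g$ commutes with $f$, and Lemma \ref{relation} applies.

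For the remaining cases, consider two germs of symmetries
\[
h(z)=z+az^{\nu+1}+\cdots,\qquad k(z)=z+bz^{\nu+1}+\cdots,\qquad a\ne0 .
\]
Since $0$ is not isolated in $E$, the flower theorem shows that, after replacing $h$ by $h^{-1}$ if necessary, $E$ meets an attracting petal of $h$. Let $\zeta=\Phi(z)$ be a Fatou coordinate there, with values in a right half-plane, so that $h$ becomes $\zeta\mapsto\zeta+1$. Let $V$ be a disc of radius $1$ in the $\zeta$-plane that meets $E$ and lies so far to the right that its translates by numbers of modulus at most $|b/a|+1$ are in the half-plane.

Since $\Phi'(z)\sim 1/(az^{\nu+1})$, the map $k$ becomes $\zeta\mapsto\zeta+b/a+o(1)$ as $\zeta\to\infty$ in a horizontal half-strip. Hence $h^{-n}\circ k\circ h^n$ converges on $V$ to the translation by $b/a$, and by Lemma \ref{discrete} it equals this translation for large $n$. We conclude that
\begin{equation}\label{translation}
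k\circ h=h\circ k,\quad\text{and }\zeta\mapsto\zeta+b/a\text{ is a symmetry on }V.
\end{equation}

If both multipliers are roots of unity, then suitable iterates of $f$ and $g$ are tangent to the identity. Taking for $h$ the one with the lower order of tangency, we see from \eqref{translation} that these iterates commute.

Otherwise we may assume that $\lambda=f'(0)$ has modulus $1$ and is not a root of unity. If $f$ and $g$ do not commute, let $h=z+az^{\nu+1}+\cdots$ be their commutator or its inverse, as required above. Apply \eqref{translation} to
\[
k=f^{-j}\circ h\circ f^j=z+a\lambda^{j\nu}z^{\nu+1}+\cdots .
\]
The distinct translations by $\lambda^{j\nu}$, $j\geq 1$, are then symmetries on one disc $V$, which contradicts Lemma \ref{discrete}. So $f$ and $g$ commute.
\end{proof}

We turn to two maps that preserve a component of $W$. For attracting basins our argument is close in spirit to \cite{LP}. It uses a theorem of Przytycki and Zdunik \cite[Complement to Theorem A]{PZ}, in the following form.

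\begin{othertheorem}\label{PZ}
Let $U$ be the immediate basin of an attracting fixed point of a rational function $v$ of degree at least two. Then there are a repelling fixed point $q\in\partial U$ of some iterate $v^l$ and a curve $\gamma:[0,\infty)\to U$ such that $v^l(\gamma(t+1))=\gamma(t)$ and $\gamma(t)\to q$ as $t\to\infty$.
\end{othertheorem}

\begin{lemma}\label{attracting}
Let $v,w\in G$ map a component $U$ of $W$ onto itself. If $v$ has a fixed point $o\in U$ with $|v'(o)|<1$, then $\mu_w=\mu_v$.
\end{lemma}

\begin{proof}
The domain $U$ lies in $N_v$, and the closed invariant set $E$ does not meet the basin of $o$. So $U$ is the immediate basin of $o$. Take $q,l,\gamma$ from Theorem \ref{PZ}. Let $\lambda$ be the multiplier of $v^l$ at $q$, and let $\psi$ be a Poincar\'e function that is univalent on $\D$. After shifting the parameter we have $\gamma=\psi\circ\xi$, with $\xi(t)\in\D$ and $\xi(t+1)=\xi(t)/\lambda$.

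The maps $z\mapsto\psi(\lambda^{-k}z)$ send a fixed connected neighborhood of $\xi([0,1])$ into $U$. By the Schwarz--Pick lemma the distances $\rho(\gamma(k),\gamma(k+1))$ are bounded, and hence
\[
\rho\bigl(w(\gamma(k)),o\bigr)=O(k).
\]
Let $B=\{z:\rho(z,o)\le1\}$. On $B$ the hyperbolic derivative of $v$ is at most some $\kappa<1$. Considering the image of a shortest geodesic from $o$ to $z$, we find $\rho(v(z),o)\le\rho(z,o)-(1-\kappa)$ for $z\notin B$. Therefore $v^n(w(\gamma(k)))\in B$ for some $n=O(k)$.

We measure diameters in the chordal metric, in which $\diam\CC=2$. Let $L\ge1$ be a Lipschitz constant for $v$, and fix $0<\varepsilon<\min\{1/L,\dist(B,E)\}$. Define symmetries on $\D$ by
\[
\sigma_{n,k}(z)=v^n\circ w\circ\psi(\lambda^{-k}z),
\]
and let $n(k)$ be the least $n\ge0$ with $\diam\sigma_{n,k}(\D)>\varepsilon$. The set $\sigma_{n,k}(\D)$ contains both $v^n(w(q))\in E$ and $v^n(w(\gamma(k)))$, so $n(k)$ exists and is $O(k)$. It is nondecreasing in $k$, and positive for large $k$. Hence there is $M$ with $n(k+1)\le n(k)+M$ for infinitely many $k$. For large such $k$,
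\[
\diam\sigma_{n(k),k}(\D)\le L\varepsilon<1,\qquad
\diam\sigma_{n(k),k}(\lambda^{-1}\D)\ge\varepsilon L^{-M}.
\]
The first inequality makes these maps a normal family, and the second shows that no limit is constant. By Lemma \ref{discrete} two of them coincide, say for $k<k'$. Replacing $z$ by $\lambda^{k'}z$ in this identity gives
\[
v^{n(k)}\circ w\circ v^{l(k'-k)}=v^{n(k')}\circ w,
\]
and Lemma \ref{relation} finishes the proof.
\end{proof}

The next lemma deals with the one case in which we cannot find an attracting basin. The automorphisms of $U$ involved then form a nondiscrete group. To contradict Lemma \ref{discrete}, we must find elements near the identity that extend to a fixed disc reaching beyond $U$. We use iterated commutators, as in the classical lemma of Zassenhaus, and conjugate them to a place where they avoid the critical points.

\begin{lemma}\label{siegel}
Let a component $U$ of $W$ be an invariant Siegel disc of $f\in G$, with center $o$. If $w\in G$ maps $U$ conformally onto itself, then $w(o)=o$.
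\end{lemma}

\begin{proof}
Suppose $w(o)\ne o$. Since $f$ has other Fatou components, we may choose the coordinate so that $U$ is bounded in $\C$. Put $\delta(z)=\dist(z,\partial U)$, using Euclidean distance. The hyperbolic density of $U$ lies between $1/(2\delta)$ and $2/\delta$. Consequently, for $z\in U$ and $\gamma\in\Aut(U)$,
\begin{equation}\label{koebe}
|\gamma'(z)|\le 4\,\delta(\gamma z)/\delta(z),\qquad \delta(z)\ge\delta(o)e^{-2\rho(z,o)} .
\end{equation}
Let $X\subset\C$ be the finite set consisting of the critical points, critical values and poles of $f$ and $w$ and the points $f(\infty)$, $w(\infty)$, with $\infty$ omitted. Define
\[
\theta(z)=\min\{1,\ \delta(z)/\dist(z,X)\},\qquad z\in U .
\]
We call the four automorphisms $f^{\pm1},w^{\pm1}$ of $U$ \emph{letters}. The \emph{cost} of a word $s_n\cdots s_1$ at $z_0\in U$ is $\sum_{j=0}^n\theta(z_j)$, where $z_j=s_j(z_{j-1})$.

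\smallskip
\emph{Step 1. There is $\varepsilon\in(0,1)$ with the following property. If a word has cost at most $\varepsilon$ at $z_0$, then its germ at $z_0$ extends to a symmetry on $V=D(z_0,2\delta(z_0))$ with values in $D(z_n,16\delta(z_n))$.}

Let $z\in U$ and $d=\dist(z,X)>0$. The germ at $z$ of each letter $s$ extends to a symmetry $D(z,d)\to\C$, and $|s''/s'|\le C_0/d$ on $D(z,d/2)$ for a constant $C_0$. For $f$ and $w$ this holds because $s''/s'$ has the form $\sum_{x\in X}m_x/(\zeta-x)$. For the inverses it follows from Koebe's theorem, since they are univalent on $D(z,d)$.

Choose $\varepsilon\le1/32$ with $e^{16C_0\varepsilon}\le2$. We show by induction that $\sigma_j=s_j\cdots s_1$ extends to $V$ and satisfies there
\[
|\sigma_j'|\le|\sigma_j'(z_0)|\exp\Bigl(16C_0\sum_{i<j}\theta(z_i)\Bigr).
\]
If this holds for $j$, then $|\sigma_j'|\le2|\sigma_j'(z_0)|$, so \eqref{koebe} gives $\sigma_j(V)\subset D(z_j,16\delta(z_j))$. The radius of this disc is $16\theta(z_j)\dist(z_j,X)\le\frac12\dist(z_j,X)$. Hence $s_{j+1}$ extends to it, with $|s_{j+1}'|\le|s_{j+1}'(z_j)|e^{16C_0\theta(z_j)}$. This completes the induction.

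\smallskip
\emph{Step 2. The function $\theta$ is small on average along a random orbit.}

The group generated by the letters contains a hyperbolic element. Indeed, the product of the half-turns about $o$ and $w(o)$ is hyperbolic, and these half-turns are limits of elements $f^i$ and $wf^iw^{-1}$. Conjugating by a suitable power of $f$ gives a second hyperbolic element with no fixed point in common with the first. High powers $\alpha,\beta$ of the two elements freely generate a Schottky group. Fix words representing $\alpha$ and $\beta$.

Let $x_1,x_2,\dots$ be independent and uniformly distributed in $\{\alpha,\beta\}$, and put $y_j=x_j\cdots x_1(o)$. Then $y_j$ is uniformly distributed on a set of $2^j$ points. These lie within hyperbolic distance $O(j)$ of $o$, and their mutual hyperbolic distances are bounded below by a constant $r_0>0$. We claim that for every $R>0$ there is $C_R$ such that
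\begin{equation}\label{mean}
\mathbb E\,\theta(\gamma y_j)\le C_R\,2^{-j/4}\qquad\text{if }\gamma\in\Aut(U)\text{ and }\rho(o,\gamma o)\le R .
\end{equation}

The $2^j$ possible values of $\gamma y_j$ are again $r_0$-separated, and lie within distance $R+O(j)$ of $o$. By \eqref{koebe}, their values of $\delta$ fall into $O(j+1)$ dyadic intervals $[t,2t)$. Let $0<\eta\le1$. The points with $\delta\in[t,2t)$ and $\theta\ge\eta$ lie within Euclidean distance $2t/\eta$ of $X$, and are at least $ct$ apart, where $c=c(r_0)>0$. By comparing areas, there are $O(\eta^{-2})$ of them. Thus
\[
\mathbb E\,\theta(\gamma y_j)\le\eta+O\bigl((j+1)\eta^{-2}2^{-j}\bigr),
\]
and the choice $\eta=2^{-j/3}$ proves \eqref{mean}.

\smallskip
\emph{Step 3. There are short words very close to the identity.}

Identify $\Aut(U)$ with $\mathrm{PSL}(2,\R)$. Let $a_t=\exp(tA)$ be the rotation about $o$ through the angle $t$, and let $b_t=wa_tw^{-1}=\exp(tB)$. Since $w(o)\ne o$, the matrix $B$ is not a multiple of $A$. The operator $\ad_A$ on $\mathfrak{sl}(2,\R)$ is diagonalizable over $\C$ and has kernel $\R A$, so $\ad_A^{\,m-1}B\ne0$ for every $m\ge1$. Define $c_1(t)=b_t$ and $c_{i+1}(t)=a_tc_i(t)a_t^{-1}c_i(t)^{-1}$. By induction,
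\begin{equation}\label{commutator}
c_m(t)=I+t^m\ad_A^{\,m-1}B+O(t^{m+1})\qquad(t\to0).
\end{equation}
Let $\Lambda\geq 1$ bound the operator norms of the matrices $\alpha^{\pm1},\beta^{\pm1}$, and fix $m$ with $2^{m/8}>\Lambda^2$.

The rotation number of $f$ is irrational. By Dirichlet's theorem, for each $n$ there is $1\le q_n\le 2^{n/8}+1$ such that $f^{q_n}=a_{t_n}$ with $0<|t_n|\le2\pi\,2^{-n/8}$. Put $e_n=c_m(t_n)$. This is a word of length $O(2^{n/8})$ in which the number of letters $w^{\pm1}$ is independent of $n$. Since $f$ fixes $o$, all its subwords move $o$ by a bounded distance. By \eqref{mean}, the expected cost of $e_n$ at $y_n$ is $O(2^{-n/8})$. By \eqref{commutator}, $e_n\ne\id$ for large $n$, and $\|e_n-I\|=O(2^{-mn/8})$.

\smallskip
\emph{Step 4. Conclusion.}

Let $S_j$ be the sum of the costs of $\alpha$ and of $\beta$ at $y_j$. By \eqref{mean}, $\mathbb E\,S_j=O(2^{-j/4})$. By Markov's inequality we can fix $j_0$ so that $\sum_{j\ge j_0}S_j\le\varepsilon/8$ with probability at least $3/4$. For large $n$, the cost of $e_n$ at $y_n$ is at most $\varepsilon/2$ with probability at least $3/4$. For each large $n$ choose an outcome in which both events occur, and put $u_n=x_n\cdots x_{j_0+1}$. After passing to a subsequence, the point $z_0=y_{j_0}$ does not depend on $n$. Set
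\[
\gamma_n=u_n^{-1}e_nu_n .
\]
Then $\gamma_n\ne\id$, while $\|\gamma_n-I\|=O(\Lambda^{2n}2^{-mn/8})\to0$.

We estimate the cost of $\gamma_n$ at $z_0$. The word $u_n$ costs at most $\varepsilon/8$ at $z_0$, and $e_n$ costs at most $\varepsilon/2$ at $u_nz_0$. The cost of $u_n^{-1}$ at $e_nu_nz_0=u_n\gamma_nz_0$ equals the cost of $u_n$ at $\gamma_nz_0$. Each point $z'$ that $u_n$ visits starting from $\gamma_nz_0$ is at hyperbolic distance $\rho(\gamma_nz_0,z_0)$ from the corresponding point $z$ that it visits starting from $z_0$. For large $n$ we therefore have $|z'-z|\le\delta(z)/2$. As $\theta(z)<1$, this implies $\theta(z')\le3\theta(z)$. The total cost is thus at most $\varepsilon/8+\varepsilon/2+3\varepsilon/8=\varepsilon$.

By Step 1, the germs of the $\gamma_n$ at $z_0$ extend to uniformly bounded symmetries on $V=D(z_0,2\delta(z_0))$. This disc meets $\partial U\subset E$. The extensions converge to the identity near $z_0$, hence on $V$ by Vitali's theorem, and none of them is the identity. This contradicts Lemma \ref{discrete}.
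\end{proof}

\begin{lemma}\label{component}
Let $f,w\in G$ map a component $U$ of $W$ onto itself, and suppose that $U$ is also a component of $N_f$. Then $\mu_w=\mu_f$.
\end{lemma}

\begin{proof}
If $U$ is an attracting or superattracting basin of $f$, this is Lemma \ref{attracting}. More generally, it is enough to find $v\in\langle f,w\rangle$ with an attracting fixed point in $U$, since Lemma \ref{attracting} then gives $\mu_f=\mu_v=\mu_w$.

\smallskip
\emph{Herman rings.} A proper holomorphic self-map of an annulus of finite modulus is an automorphism. So $w^2$ is a rotation of $U$ and commutes with $f$, and Lemma \ref{relation} applies.

\smallskip
\emph{Siegel discs.} Identify $U$ with $\D$ so that $f$ is an irrational rotation. Then $w$ becomes a finite Blaschke product $b$. If $\deg b=1$, then $b$ is a rotation by Lemma \ref{siegel}, and $w$ commutes with $f$.

Let $\deg b\ge2$. If $b(0)=0$, take $v=w$. Otherwise $|b(z)|-|z|$ is positive at $0$ and negative at a zero of $b$, so it vanishes somewhere in $\D$. Hence $e^{it}b$ has a fixed point in $\D$ for some $t\in\R$. This point is attracting by the Schwarz lemma, so it persists when $t$ is varied slightly. Thus $v=f^n\circ w$ has an attracting fixed point in $U$ for a suitable $n$.

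\smallskip
\emph{Parabolic basins.} Let $p\in\partial U$ be the parabolic fixed point. If $f^j(w(p))=p$ for some $j\ge0$, then Lemma \ref{fixed} gives $\mu_{f^j\circ w}=\mu_f$. Hence $w^\sharp\mu_f=(f^j\circ w)^\sharp\mu_f=\mu_f$, as required. So assume that
\begin{equation}\label{notp}
f^n(w(p))\in E\setminus\{p\}\qquad\text{for all }n\ge0 .
\end{equation}

For large $R$, the inverse $\chi$ of the attracting Fatou coordinate extends univalently to a neighborhood of
\[
\Omega=\{\Re\zeta\ge R\}\cup\{|\Im\zeta|\ge R\}.
\]
It takes values in $U$, satisfies $f(\chi(\zeta))=\chi(\zeta+1)$, and tends to $p$ as $\zeta\to\infty$ in $\Omega$. (The set $\chi(\Omega)$ consists of an attracting petal and the two regions where the basin overlaps the adjacent repelling petals and the horn maps are defined; see \cite{Sh}.) Let
\[
Q=\chi\bigl(\{R\le\Re\zeta\le R+1,\ |\Im\zeta|\le R\}\bigr),
\]
a compact connected subset of $U$. Every point of $\chi(\partial\Omega)$ has a forward iterate in $Q$.

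Given a real number $s_0\ge R$, choose $n$ so that $f^n(w(\chi(s_0)))$ lies in the interior of $\chi(\Omega)$. The curve $s\mapsto f^n(w(\chi(s)))$, $s\ge s_0$, stays in $U$ and tends to $f^n(w(p))$. By \eqref{notp}, this limit is outside the compact set $\chi(\Omega)\cup\{p\}$. So the curve meets $\chi(\partial\Omega)$ at some parameter $s\ge s_0$. After increasing $n$, we have $f^n(w(\chi(s)))\in Q$. Moreover $\chi(s)\in f^m(Q)$, where $m=\lfloor s-R\rfloor$. Thus there are arbitrarily large $m$ such that, for some $n$, the map $v=f^n\circ w\circ f^m$ sends a point of $Q$ into $Q$.

Let $\Delta=\{z\in U:\rho(z,Q)<1\}$, a relatively compact subdomain of $U$. Some iterate of $f$ maps $\overline\Delta$ into $\chi(\{\Re\zeta>R\})$. Under the translations $\zeta\mapsto\zeta+m$, the hyperbolic diameter of a compact subset of this half-plane tends to $0$. By the Schwarz--Pick lemma, the $\rho$-diameter of $f^m(\Delta)$ tends to $0$, and that of $v(\Delta)$ is no larger. For large $m$ as above we get $v(\Delta)\subset\{\rho(z,Q)<1/2\}$. So $v$ maps $\Delta$ into a compact subset of itself, and has an attracting fixed point there.
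\end{proof}

The theorems can now be deduced.

\begin{proof}[Proof of Theorem \ref{same}]
Replacing $f$ by an iterate, we may assume that all its periodic Fatou components are invariant. They form a finite nonempty collection $\mathcal U$. The map $g$ sends each component of $N_f$ onto a component. By Sullivan's theorem there is $m\ge1$ such that $h=f^m\circ g$ maps every member of $\mathcal U$ onto a member of $\mathcal U$. Some iterate $w$ of $h$ therefore maps some $U\in\mathcal U$ onto itself.

For $G=\langle f,h\rangle$ we have $E(G)=J_f$, which is not smooth. Lemma \ref{component} gives $\mu_h=\mu_w=\mu_f$. Hence
\[
g^\sharp\mu_f=g^\sharp(f^m)^\sharp\mu_f=h^\sharp\mu_f=\mu_f .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{semigroup}]
(a) Suppose that $E$ is not smooth and that $h\in G$ has no weakly attracting cycle. Lemma \ref{super} gives $E=J_h$. Then Theorem \ref{same} gives $J_f=J_h=J_g$, a contradiction.

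(b) Passing to iterates, assume that $f$ and $g$ fix $p$. Suppose that $E$ is not smooth. If $p\in E$, then $\mu_f=\mu_g$ by Lemma \ref{fixed}. If not, both maps preserve the component $U$ of $W$ containing $p$, and both multipliers have modulus at most $1$. If one has modulus less than $1$, then $\mu_f=\mu_g$ by Lemma \ref{attracting}. Otherwise both maps lift to rotations of the universal covering disc of $U$, so they commute, and again $\mu_f=\mu_g$. Each case contradicts $J_f\ne J_g$. Hence $E$ is smooth.

Now let $p$ be superattracting for $f$, and suppose that $E$ is a circle or an arc. By Lemma \ref{super}, $p$ lies in a component $U$ of $W$. This domain is simply connected, and $\partial U=E$. Since $W$ has at most two components and $f$ and $g$ are surjective, $U$ is completely invariant under both maps. So both have degree at least two on $U$, and $p$ is attracting for both. As in the proof of Lemma \ref{attracting}, $U$ is the immediate basin of $p$ for each of them. Then $J_f=\partial U=J_g$, a contradiction.
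\end{proof}

The next proof is Klein's combination argument, with grand orbits in place of orbits of groups. Bullett \cite{Bu} has used that argument for holomorphic correspondences in another setting.

\begin{proof}[Proof of Theorem \ref{klein}]
Call $z$ and $z'$ \emph{$f$-equivalent} if $f^m(z)=f^n(z')$ for some $m,n\ge0$. We first find an open disc $D_1\subset N_f$ in which no two distinct points are $f$-equivalent. Let $P$ be a small disc about a point of the weakly attracting cycle, or an attracting petal at such a point. Let $k$ be the period of the Fatou component containing $P$. We may assume that $f^k$ maps $P$ injectively into itself. The Koenigs or Fatou coordinate shows that $P$ contains a disc $D_1$ disjoint from all $f^{jk}(D_1)$, $j\ge1$.

Suppose that $f^m(z)=f^n(z')$ with $z,z'\in D_1$ and $m\le n$. Then $k$ divides $n-m$, and after applying further iterates we may assume that $k$ divides both $m$ and $n$. Injectivity gives $z=f^{n-m}(z')$, whence $m=n$ and $z=z'$.

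The map $g$ has a disc with the same property. Conjugate $g$ by a M\"obius map so that, for the resulting map $\tilde g$, this disc $D_2$ satisfies $D_1\cup D_2=\CC$. The annulus $A=D_1\cap D_2$ separates $J_f\subset\CC\setminus D_1$ from $J_{\tilde g}\subset\CC\setminus D_2$.

Let $O$ be the set of endpoints of chains $z_0,\dots,z_n$ with $z_0\in A$ in which consecutive points are $f$-equivalent or $\tilde g$-equivalent. Then $O$ is open, contains $A$, and is completely invariant under both maps. In a shortest chain from $A$ to a given point, consecutive points are distinct and the two kinds of step alternate. An $f$-step that starts in $D_1$ ends in $N_f\setminus D_1\subset D_2$, and a $\tilde g$-step that starts in $D_2$ ends outside $D_2$, hence in $D_1\subset N_f$. By induction the endpoint lies in $N_f$.

So $\CC\setminus O$ is a closed completely invariant set containing $J_f$, and it therefore contains $E(\langle f,\tilde g\rangle)$. The latter set omits $A$ and meets both components of $\CC\setminus A$.
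\end{proof}

In Example \ref{exklein}, the map $f$ is injective on $P=D(0,1/2)$ and satisfies $|f(z)|\le\frac34|z|$ there. The disc $D_1=D(3/10,1/25)$ lies in $\{0.26<|z|<0.34\}$, and its forward images lie in $\{|z|<0.255\}$. Also $D_2=M(D_1)$ is the exterior of the circle $|z-3/10|=1/40$. The proof above thus gives the assertion made in that example.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (b), let $J_g\ne J_f$, and suppose that $E=E(\langle f,g\rangle)$ is not $\CC$. By Lemma \ref{super} we have $E=J_f$. So $J_f$ is not smooth and is completely invariant under $g$. Theorem \ref{same} gives $J_g=J_f$, a contradiction. Hence (a) holds.

Conversely, if $f$ has a weakly attracting cycle, then Theorem \ref{klein}, applied to the pair $(f,f)$, shows that (a) fails for a M\"obius conjugate of $f$. If $J_f$ is a circle or an arc, then (a) fails by Example \ref{exsmooth}.
\end{proof}

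\end{document}
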